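\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\real}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\out}{\mathrm{out}}
\newcommand{\res}{\mathrm{res}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Instability of Slowly Rotating Galaxies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A spherical galaxy whose distribution is a decreasing function of the particle energy is a stable steady state of the Vlasov-Poisson system. We prove that arbitrarily slow rotation can destroy this stability. For an open set of rotation laws, concentrated on the more tightly bound stars, the galaxies that branch off from a stable polytrope have non-axisymmetric growing modes. If $\kappa$ is the intensity of rotation, the frequency is of order $\kappa$ and the growth rate is an explicit multiple of $\kappa^2$ to leading order. For laws that are affine in the angular momentum this holds for every small $\kappa$. For general laws, which flatten the galaxy, it holds outside a set of parameters of vanishing measure. In both cases the galaxies are nonlinearly unstable.
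\end{abstract}
\maketitle

\section{Introduction}

We ask whether a stable galaxy remains stable when it is set into slow rotation. The distribution $f(t,x,v)\ge0$ of its stars obeys the Vlasov-Poisson system (VP)
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+\nabla_xU\cdot\nabla_vf=0,\qquad U=\frac1{|\cdot|}*\rho,\qquad \rho=\int_{\real^3}f\,dv .
\end{equation}
Strauss and Wu \cite{SW22} constructed a global continuum of steady states of fixed mass of the form
\begin{equation}\label{ansatz}
Q_\kappa=\phi(E,\kappa L_3),\qquad E=\tfrac12|v|^2-U(x)-\alpha,\qquad L_3=x_1v_2-x_2v_1 .
\end{equation}
It starts at a sphere $Q_0=F(E)$, where $F=\phi(\cdot,0)$. If $F$ is decreasing, this sphere is orbitally stable under perturbations without any symmetry \cite{LMR}. We show that the continuum can be unstable arbitrarily close to its starting point.

To first order in $\kappa$ the rotation is described by the \emph{rotation profile}
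\[
h(E)=\partial_L\phi(E,0)/F(E),\qquad E_{\min}\le E\le0,
\]
where $E_{\min}$ is the least energy in $Q_0$. We write $\langle h\rangle$ for the mean of $h$ with respect to the mass $Q_0\,dx\,dv$. Following Lynden-Bell \cite{LB}, we may also reverse the sense of rotation of a fraction of the stars. This gives the steady states
\[
Q_{\kappa,\tau}=\phi^\tau(E,\kappa L_3),\qquad \phi^\tau(E,L)=\tfrac{1+\tau}2\phi(E,L)+\tfrac{1-\tau}2\phi(E,-L),\qquad 0<\tau\le1 ,
\]
which have the same density as $Q_\kappa=Q_{\kappa,1}$. By reflection we may take $\kappa>0$. A \emph{growing mode} is a solution $e^{-i\omega t}g(x,v)$ of the linearized system with $\im\omega>0$ and with $0\ne g\in L^6$ supported in $\{E\le0\}$. Here are our main results.

\begin{theorem}\label{main}
Let $Q_0$ satisfy assumptions {\rm(I)--(III)} of Section \ref{setup}. For instance, let $F=(E)_-^\nu$ with $1<\nu<\frac72$, $\nu\ne\frac32$. Then there exist $E_*\in(E_{\min},0)$, $c_*>0$, an even integer $m\ge4$, and an open dense subset $\mathcal U$ of the nonempty open cone
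\[
\mathcal C=\Big\{h\in C^\infty[E_{\min},0]\ \Big|\ h>0,\ \max_{E_*\le E\le0}h<c_*\langle h\rangle\Big\}
\]
with the following property. For each $h\in\mathcal U$ there are $\Omega,\Gamma>0$ such that, for every $\phi$ as in {\rm(I)} with rotation profile $h$:

$\bullet$\ \ For all $\tau\in(0,1]$ outside a set whose measure tends to zero as $\kappa\to0$, the galaxy $Q_{\kappa,\tau}$ has a growing mode with azimuthal wave number $m$ and
\begin{equation}\label{omega}
\re\omega=m\kappa\tau\,(\Omega+o(1)),\qquad \im\omega=m^2\kappa^2\tau^2\,(\Gamma+o(1)).
\end{equation}

$\bullet$\ \ If $\phi$ is affine in $L$ near $L=0$, then $Q_\kappa$ has such a mode for every sufficiently small $\kappa>0$.
\end{theorem}

\begin{theorem}\label{nonlinear}
Let $Q$ be a compactly supported steady state \eqref{ansatz} with $\phi$ as in {\rm(I)}, $\alpha<0$ and $\kappa$ arbitrary. If $Q$ has a growing mode, then there is $\epsilon_0>0$ with the following property. For every small $\delta>0$ there is a smooth compactly supported solution $f\ge0$ of VP such that
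\[
\|f(0)-Q\|_{L^1\cap L^\infty}\le C\delta,\qquad \inf_\sigma\|f(t_\delta)-Q\circ\sigma\|_{L^1}\ge\epsilon_0
\]
at a time $t_\delta\le C|\log\delta|$. The infimum is over all rigid motions of $\real^3$. The initial data are supported in a fixed compact set.
\end{theorem}

Theorem \ref{nonlinear} applies to $Q_{\kappa,\tau}$, since $\phi^\tau$ also satisfies (I). Theorem \ref{main} follows from a criterion, Theorem \ref{criterion}, that applies to every rotation profile and gives formulas for $\Omega$ and $\Gamma$.

A \emph{simple example} is $\phi=(E)_-^\nu(1+h(E)L+CL^2)$ with $h\in\mathcal U$ and $C$ large. It satisfies the hypotheses of \cite{SW22}, and its rotating galaxies are not spherical. If the term $CL^2$ is cut off near $L=0$, the second statement of Theorem \ref{main} applies. The continuum then begins with a whole arc of unstable galaxies.

The mechanism is the following. In a spherical potential the plane of each orbit is fixed, so the linearized system has an infinite dimensional kernel. Rotation splits off from this kernel a family of slow modes, in which the orbital planes precess collectively. Such a mode lags behind the stars that carry it and has negative energy. It also resonates with stars on closed orbits. If those stars rotate more slowly than the mode, they take energy from it, and it grows. The condition $h\in\mathcal C$ ensures that they do. We make no claim about profiles that fail our criterion, and we do not know whether the exceptional set of $\tau$ is really needed.

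\bigskip
Slowly rotating solutions of VP were first constructed by Rein \cite{Rein}, and with fixed mass in \cite{SW17}. Rein and Guo \cite{RG} obtained axisymmetric states that are stable under axisymmetric perturbations. Guo and Lin \cite{GL} gave an instability criterion for spherical models. We know of no earlier proof that slow rotation destabilizes a stable galaxy.

The question has been disputed in astrophysics. The closest earlier work is by Papaloizou, Palmer and Allen \cite{PPA,APP}, who proposed that a small amount of rotation causes a bar instability of otherwise stable spheres. Sellwood and Valluri \cite{SV} repeated the simulations and found no growth, and the review \cite{Merritt} concludes that this instability appears not to exist. Meza \cite{Meza} suggested on numerical grounds that rotating isotropic spheres might generally be stable. The rotational instabilities computed in \cite{Rozier,Breen} occur at substantial rotation or anisotropy. Our theorem does not conflict with these computations. Our modes grow slowly and have $m\ge4$, whereas \cite{Meza,Rozier,Breen} examined $m\le2$.

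Several of the ideas we use are classical. The exchange of energy between a wave and resonant stars is due to Lynden-Bell and Kalnajs \cite{LBK}, and was applied to warps in \cite{NT}. The growth of negative energy modes of rotating stars is the Chandrasekhar-Friedman-Schutz mechanism \cite{FS}. The reduction to an operator equation for the potential, and the passage from linear to nonlinear instability, follow the approach of \cite{GS,Lin,GL}.

The main difficulty is that the orbits in a flattened galaxy need not be integrable, and the flattening has the same order $\kappa^2$ as the growth rate. We compute the resolvent of the stellar flow on a single function only. Everything else is controlled by a weak $L^1$ inequality, using the fact that $\tau$ moves the frequency of the mode without changing any orbit.

\bigskip
Section \ref{setup} contains the assumptions and Section \ref{orbits} describes the orbits of the sphere. In Section \ref{slow} we state the criterion and verify it on $\mathcal U$. Sections \ref{disp} and \ref{growing} prove the criterion. Section \ref{nonlin} proves Theorem \ref{nonlinear}.

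\section{Setup and Basic Assumptions}\label{setup}

We write $r=|x|$ and $\Psi=U+\alpha$, and we assume the following.
\begin{enumerate}[(I)]
\item $\phi(E,L)=F(E)p(E,L)$, where $p$ is smooth and positive with $p(E,0)=1$. The function $F$ is $(E)_-^\nu$ times a smooth positive function, $\nu>1$, and $F'<0$ for $E<0$.
\item $Q_0$ is a spherical solution with $\alpha_0<0$ whose density $\rho_0$ is supported on a ball $\overline{B_R}$. The linearization at $(\rho_0,\alpha_0)$ of the equations \eqref{steady} below is an isomorphism on axisymmetric densities that are even in $x_3$.
\item The logarithmic slope $-r\rho_0'/\rho_0$ is strictly increasing on $(0,R)$.
\end{enumerate}
We set
\[
w=-F',\qquad a=Fh=\partial_L\phi(\cdot,0).
\]
Both functions are H\"older continuous, have locally bounded variation and vanish for $E\ge0$. Also $F\le Cw$ on $[E_{\min},0]$.

Integration of \eqref{ansatz} in $v$ sees only the even part of $\phi$ in $L$. Thus a steady state of mass $M_0$ is a solution of
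\begin{equation}\label{steady}
\rho=\Psi_+^{\nu+3/2}\,G\big(\kappa^2(x_1^2+x_2^2),\Psi\big),\qquad \Psi=\frac1{|\cdot|}*\rho+\alpha,\qquad\int\rho\,dx=M_0,
\end{equation}
with a smooth function $G$.

\begin{lemma}
The polytropes $F=(E)_-^\nu$ with $1<\nu<\frac72$, $\nu\ne\frac32$, satisfy {\rm(II)} and {\rm(III)}.
\end{lemma}
\begin{proof}
By \cite[Lemma 4.3]{SW22}, (II) holds if the mass of the spherical solutions has nonzero derivative with respect to the central density. By \cite[Proposition 3.1]{SW22}, this is the case for $\nu\ne\frac32$.

For (III), let $n=\nu+\frac32<5$, $\mathsf u=-4\pi r\rho_0/\Psi_0'$ and $\mathsf v=-r\Psi_0'/\Psi_0$. The slope is $n\mathsf v$, and
\[
r\mathsf u'=\mathsf u(3-\mathsf u-n\mathsf v),\qquad r\mathsf v'=\mathsf v(\mathsf u+\mathsf v-1).
\]
Near $r=0$ we have $\mathsf u+3\mathsf v=3+c(5-n)r^2+O(r^4)$ with $c>0$. On the line $\mathsf u+3\mathsf v=3$ we have $r(\mathsf u+3\mathsf v)'=(5-n)\mathsf{uv}>0$. Hence $\mathsf u+3\mathsf v>3$ on $(0,R)$, and so $\mathsf v'>0$.
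\end{proof}

\begin{lemma}\label{curve}
For small $\kappa$, \eqref{steady} has a unique solution near $(\rho_0,\alpha_0)$. It satisfies $\Psi_\kappa=\Psi_0+O(\kappa^2)$ in $C^1(\real^3)$, and
\[
\Psi_\kappa=\Psi_0+\kappa^2\Psi^{(2)}+O(\kappa^4)
\]
in every $C^k$ norm on compact subsets of $B_R$. The function $\Psi^{(2)}$ contains only spherical harmonics of degrees $0$ and $2$.
\end{lemma}
\begin{proof}
Since $\nu+\frac32>2$, the equations are $C^2$ in $(\rho,\alpha,\kappa^2)$ in the supremum norm. The implicit function theorem gives a curve that is $C^2$ in $\kappa^2$. The nonlinearity is smooth where $\Psi>0$, so interior elliptic estimates give the $C^k$ bounds. The linear equation for $\Psi^{(2)}$ commutes with rotations, and its source is $x_1^2+x_2^2$ times a radial function. By (II), the components of all other degrees vanish.
\end{proof}

We put $E_\kappa=\frac12|v|^2-\Psi_\kappa$ and
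\[
\cL_\kappa=-i(v\cdot\nabla_x+\nabla\Psi_\kappa\cdot\nabla_v),
\]
a self-adjoint operator on $L^2(\real^6)$.

\section{Non-rotating Orbits}\label{orbits}

Let $\Lambda=|x\times v|$ and $\mathcal D=\{E_0<e,\ \Lambda>0\}$. We take $e>0$ so small that $\mathcal D$ is bounded and its circular orbits stay in a compact subset of $B_R$. Let $T$ be the radial period of an orbit, and let $\Theta$ be the angle swept from pericenter to apocenter.

\begin{lemma}\label{angle}
{\rm(a)} On $\mathcal D$ we have $\Theta=\frac\pi2+\Lambda\,\Theta_1$. Here $T$ and $\Theta_1$ are positive $C^1$ functions of $(E_0,\Lambda^2)$, up to the boundary.

{\rm(b)} On the set of orbits contained in $B_R$, the functions $T$ and $\Theta$ are smooth on phase space, $\Theta<\pi$, and $d\Theta\ne0$.
\end{lemma}
\begin{proof}
We use H\'enon's variables \cite{Henon}, $y=r^2$ and $Y(y)=-2y\Psi_0$. Then
\[
(r\dot r)^2=2E_0y-\Lambda^2-Y(y)=(y-y_1)(y_2-y)\,Y[y_1,y,y_2],
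\]
where $y_1\le y_2$ are the turning points and brackets denote divided differences. If $\mu(r)$ is the enclosed mass, then $2Y''=4\pi\rho_0+\mu/r^3$. So $Y\in C^4$, $Y''>0$ and $Y'''<0$, including at $y=0$, and $Y$ is smooth on $[0,R^2)$. With $y=y_1+(y_2-y_1)\sin^2\frac\vartheta2$ we get
\begin{equation}\label{periods}
T=\int_0^\pi\frac{d\vartheta}{Y[y_1,y,y_2]^{1/2}},\qquad \Theta=\frac\Lambda2\int_0^\pi\frac{d\vartheta}{y\,Y[y_1,y,y_2]^{1/2}} .
\end{equation}
Since $\Lambda^2=y_1y_2Y[y_1,0,y_2]$, the expression for $\Theta$ becomes $\frac\pi2$ if we replace $Y[y_1,y,y_2]$ by $Y[y_1,0,y_2]$. The difference of these two quantities is $yY[0,y_1,y,y_2]$. This gives the form of $\Theta$ and the sign of $\Theta_1$. The Jacobian of $(y_1+y_2,y_1y_2)\mapsto(E_0,\Lambda^2)$ has modulus $\frac12Y[y_1,y_1,y_2]Y[y_1,y_2,y_2]>0$. Therefore smooth symmetric functions of $(y_1,y_2)$ are smooth in $(E_0,\Lambda^2)$, even at circular orbits. This proves (a) and the smoothness in (b).

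Next let $s=1/r$ and $V(s)=-\Psi_0(1/s)$, so that $V'=-\mu$ and $V''=4\pi r^4\rho_0$. With turning points $s_1<s_2$ and $s=s_1+(s_2-s_1)\sin^2\frac\vartheta2$, we have
\[
\Theta=\int_0^\pi\frac{d\vartheta}{\sqrt{1+q}},\qquad q=\frac{(s_1+s_2)V[s_1,s,s_2]}{-V[s_1,s_2]}=\frac{s_1+s_2}{s_2-s_1}\cdot\frac{\int k_1V''d\sigma}{\int k_2V''d\sigma}>0 .
\]
Here $k_1(\sigma)$ is the hat function on $[s_1,s_2]$ with value $1$ at $s$, and $k_2(\sigma)=\min\{1,(\sigma-s_1)_+/(s_2-s_1)\}$. Thus $\Theta<\pi$.

Now dilate $(s_1,s,s_2)$. The logarithmic derivative of $q$ is the mean of $\sigma V'''/V''$ with weight $k_1V''$ minus its mean with weight $k_2V''$. By (III), the function $\sigma V'''/V''=-4-r\rho_0'/\rho_0$ is strictly decreasing in $\sigma$. The ratio $k_1/k_2$ is nonincreasing and nonconstant. By Chebyshev's inequality the derivative is positive. The same holds for a circular orbit, with $k_1$ replaced by a point mass at $s_1$. So $\Theta$ has nonzero derivative under dilation.
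\end{proof}

The torus $\mathbb T^2$ acts on $\mathcal D$ in the usual way. The element $(\theta_1,\theta_2)$ follows the flow for time $T\theta_1/2\pi$ and then rotates about $x\times v$ by the angle $\theta_2-\Theta\theta_1/\pi$. This action is generated by the radial action and $\Lambda$. It preserves volume and commutes with rotations. Its derivative is $O(1/\Lambda)$, and it is smooth on the orbits contained in $B_R$. After integration over the angles, the volume element is a constant times $T\Lambda\,d\Lambda\,dE_0$.

For $k=(j,n)\in\mathbb Z^2$ let $g_k$ be the Fourier component of weight $k$ of a function $g$ on $\mathcal D$, and let $Pg=g_0$. Then
\begin{equation}\label{freq}
\cL_0g_k=\lambda_kg_k,\qquad \lambda_k=\frac2T(\pi j+n\Theta).
\end{equation}
If $\psi=\mathsf R(r)Y_l(x/r)$ has degree $l$, then $\psi_k=0$ unless $|n|\le l$ and $n\equiv l \pmod 2$. The Funk-Hecke formula gives
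\begin{equation}\label{funk}
P\psi=P_l(0)\,\overline{\mathsf R}\;Y_l\Big(\frac{x\times v}\Lambda\Big),\qquad \int b(E_0)P\psi\,dv=P_l(0)^2\,Y_l\Big(\frac xr\Big)\int b(E_0)\overline{\mathsf R}\,dv .
\end{equation}
Here $P_l$ is the Legendre polynomial and $\overline{\mathsf R}(E_0,\Lambda^2)$ is the time average of $\mathsf R$ on the orbit.

\section{Slow Modes}\label{slow}

Fix $m\ge2$. Let $H$ be the space of $\psi\in\dot H^1(\real^3)$ with azimuthal wave number $m$, and let $H_l$ be its subspace of degree $l\ge m$. We identify Hermitian forms on $H$ with operators from $H$ to $H^*$. Define
\begin{gather*}
A[\psi]=\frac1{4\pi}\int|\nabla\psi|^2dx-\iint w(E_0)|\psi|^2dx\,dv,\\
N_b[\psi]=\iint b(E_0)|P\psi|^2dx\,dv,\qquad M=A+N_w .
\end{gather*}
These forms do not couple different degrees. The form $N_b$ is compact and vanishes in odd degree. In degree one the radial operator of $A$ annihilates the positive function $-\Psi_0'$, so it is nonnegative. Hence $A$ is positive in all higher degrees, and by compactness it is coercive on $H$. In particular $A\ge\beta M$ for some $\beta\in(0,1)$.

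A \emph{slow mode} is a solution of
\begin{equation}\label{mode}
N_au=\Omega Mu,\qquad \Omega\ne0,\qquad M[u]=1 .
\end{equation}
It is \emph{simple} if its eigenspace in $H$ has dimension one. It then has a single even degree $l$. Since $P$ is bounded on every $L^p$, elliptic regularity shows that $u$ is Lipschitz. Put
\[
\cR=\{(j,n)\ |\ n\text{ even},\ 0<|n|\le l,\ \tfrac12<-j/n<1\}.
\]
By Lemma \ref{angle}, for $k$ in this finite set the zeros of $\lambda_k$ in $\{E_0\le0\}$ lie on a regular hypersurface that stays away from $\Lambda=0$. We call the corresponding orbits \emph{resonant}. Therefore
\[
W_b[\psi]=\sum_{k\in\cR}\iint b(E_0)\,|\psi_k|^2\,\delta(\lambda_k)\,dx\,dv
\]
is a bounded form on $H_l$ for every continuous $b$ that vanishes for $E\ge0$.

\begin{theorem}\label{criterion}
Assume {\rm(I)--(III)}. Let $(\Omega,u)$ be a simple slow mode such that
\begin{equation}\label{Gamma}
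\Gamma:=\pi\,\Omega\;W_{\Omega w-a}[u]>0 .
\end{equation}
Then both statements of Theorem \ref{main} hold with these $m$, $\Omega$ and $\Gamma$.
\end{theorem}

In the rest of this section we verify \eqref{Gamma}. Since $\Theta$ is not constant, there is an even $l\ge4$ for which some resonant orbit has negative energy. We fix such an $l$ and take $m=l$. Let $E_*$ be the least energy of a resonant orbit. Then $E_{\min}<E_*<0$.

For $b\ge0$, $b\not\equiv0$, let
\[
\Omega^*(b)=\max_{H}\,N_b/A .
\]
The maximum is attained only in degree $l$, because $A$ increases with the degree and $P_l(0)^2$ decreases along even $l$. Replacing the radial factor $\mathsf R$ by $|\mathsf R|$ does not decrease the quotient. By the strong maximum principle, a nonnegative maximizer is positive for $r>0$. Hence the maximizer $u_b$ is unique up to a scalar. The next lemma says that it can be made to interact with the resonant stars.

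\begin{lemma}\label{FGR}
There is $b\in C_c^\infty(E_{\min},0)$, $b\ge0$, such that $W_w[u_b]>0$.
\end{lemma}
\begin{proof}
By the dilation argument of Lemma \ref{angle}, there is a non-circular orbit with $E_0<0$ and $\lambda_k=0$ for some $k=(j,n)\in\cR$. We may choose it so that $\partial\Theta/\partial y_1\ne0$. Otherwise the level curve of $\Theta$ would continue with $y_2$ constant down to $y_1=0$. The energy $\frac12Y[y_1,y_2]$ only decreases along the way, and we would contradict $\Theta\to\frac\pi2$. Let $y_0$ be the apocenter of this orbit. Nearby, the resonant orbits form a smooth arc $y_1=y_1(y_2)$.

Let $E_1=-\Psi_0(\sqrt{y_0})$, and let $b$ run through smooth approximations of $\delta(E-E_1)$. Normalize the radial factor of $u_b$ to have maximum $1$. The numbers $\Omega^*(b)$ are bounded above and away from zero, and $\Delta u_b$ is uniformly bounded with support in $\overline{B_R}$. So a subsequence converges uniformly to a function $\psi=\mathsf R\,Y_l$ with $\mathsf R>0$. By \eqref{funk},
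\[
A\psi=c\,Y_l\;v_1\int_0^1\overline{\mathsf R}\big(E_1,\,r^2v_1^2(1-\xi^2)\big)\,d\xi,\qquad v_1=\sqrt{2(E_1+\Psi_0)_+},\quad c>0 .
\]
It suffices to show that $W_w[\psi]>0$.

Since $\Delta\psi$ is bounded and $l>2$, we have $\mathsf R'=O(r)$. Thus $\mathsf R$ is Lipschitz as a function of $y\ge0$, and it is locally $C^{1,1}$ for $y>0$. By \eqref{periods}, $\overline{\mathsf R}(E_1,\cdot)$ is Lipschitz. Near the circular orbit this holds because it is a symmetric $C^{1,1}$ function of $(y_1,y_2)$. Also $\overline{\mathsf R}(E_1,0)>0$. So the radial factor on the right side is a positive multiple of $(y_0-y)_+^{1/2}$ plus a Lipschitz function. It follows that
\begin{equation}\label{sing}
\mathsf R=c_1(y_0-y)_+^{5/2}+\mathsf R_1,\qquad c_1\ne0,\qquad \mathsf R_1\in C^{2,1}_{\rm loc}(0,\infty).
\end{equation}

On a resonant orbit, $\psi_k$ is the product of two factors. The first is the $n$th Fourier coefficient of $Y_l$ on the great circle of the orbit. It is nonzero for almost every orientation, since $l-n$ is even. The second is $\mathcal I/T$, where
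\[
\mathcal I(y_2)=\int_0^\pi\mathsf R(y)\,\frac{\cos n\varphi}{Y[y_1,y,y_2]^{1/2}}\,d\vartheta
\]
and $\varphi(\vartheta,y_2)$ is the polar angle measured from pericenter. At $\vartheta=\pi$ we have $\cos n\varphi=\pm1$ and $\partial y/\partial y_2=1$. For $y_2<y_0$, formula \eqref{sing} shows that $\mathcal I'''$ is a bounded function plus the integral of $(y_0-y)^{-1/2}$ against a smooth weight that is nonzero at $\vartheta=\pi$. Since $y_0-y$ is comparable to $y_0-y_2+(\pi-\vartheta)^2$, this integral diverges as $y_2\nearrow y_0$. So $\mathcal I\not\equiv0$, and $W_w[\psi]>0$.
\end{proof}

\begin{proposition}\label{generic}
For small $c_*>0$, the set $\mathcal U$ of $h\in\mathcal C$ that have a simple slow mode with $\Omega>0$ and $\Gamma>0$ is open and dense in $\mathcal C$.
\end{proposition}
\begin{proof}
Simple modes depend continuously on $h$, so $\mathcal U$ is open. A test function whose radial factor is $1$ on $(0,R)$ gives $\Omega^*(a)\ge c\langle h\rangle$. Since $a\le Chw$, we may choose $c_*$ so that every $h\in\mathcal C$ satisfies
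\begin{equation}\label{slowout}
a\le\tfrac12\beta\,\Omega^*(a)\,w\qquad\text{on }[E_*,0].
\end{equation}

Take $b$ from Lemma \ref{FGR}. The top eigenvalue of $N_{(1-s)a+sb}$ relative to $A$ is simple for all $s\in[0,1]$, so its eigenfunction is analytic in $s$. The value of $W_w$ on it is positive at $s=1$, hence for all but finitely many $s$. Thus $a_1=a+\epsilon b$ satisfies $W_w[u_{a_1}]>0$ for some arbitrarily small $\epsilon>0$. Let $s_*=\Omega^*(a_1)\ge\Omega^*(a)$. The identity
\[
N_{a_1+s_*w}-s_*M=N_{a_1}-s_*A
\]
shows that $u_{a_1}$ is a simple slow mode for $a_1+s_*w$, with eigenvalue $s_*$.

Let $0\le\tilde w\le w$ be obtained by cutting $w$ off smoothly in a very small neighborhood of $E=0$. Then $a_1+s_*\tilde w$ has a simple slow mode in $H_l$ with $W_w>0$ and with eigenvalue within $\beta s_*/4$ of $s_*$. Consider the family $a_1+s\tilde w$, $0\le s\le s_*$. By Rellich's theorem \cite[Ch.~VII]{Kato}, this mode continues analytically to $(\Omega(s),u(s))$ as long as $\Omega(s)\ne0$. We have
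\[
0\le\Omega'(s)=N_{\tilde w}[u(s)]\le1-\beta .
\]
So $\Omega(s)\ge\frac34\beta s_*$, and the branch exists on all of $[0,s_*]$. By analyticity, it is simple and has $W_w[u(s)]>0$ for all but finitely many $s$. Take such an $s$, with $s$ and $\epsilon$ small. By \eqref{slowout},
\[
\Omega(s)w-(a_1+s\tilde w)\ge\tfrac18\beta s_*w\qquad\text{on }[E_*,0].
\]
Hence $\Gamma>0$. The profile $h+(\epsilon b+s\tilde w)/F$ is as close to $h$ in $C^\infty$ as we wish.
\end{proof}

Theorem \ref{main} is thereby reduced to Theorem \ref{criterion}.

\section{The Dispersion Operator}\label{disp}

Fix a mode $(\Omega,u)$ as in Theorem \ref{criterion}. Let
\[
w_\kappa=-\partial_E\phi^\tau(E_\kappa,\kappa L_3)=w(E_\kappa)+O(\kappa),\qquad a_\kappa=\partial_L\phi^\tau(E_\kappa,\kappa L_3)=\tau a(E_\kappa)+O(\kappa).
\]
These weights are affine in $\tau$ and commute with the self-adjoint operator
\[
X=\cL_\kappa/(m\kappa),
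\]
which does not depend on $\tau$. Let $\one_\kappa$ be the indicator of $\{E_\kappa<0\}$ and $\iota\psi=\one_\kappa\psi$. The operators $\iota:H\to L^2(\real^6)$ are compact and converge in norm to the operator $\iota_0$ for $\kappa=0$.

For $\psi\in H$ we have $\nabla\psi\cdot\nabla_vQ_{\kappa,\tau}=im\kappa(a_\kappa-w_\kappa X)\psi$. So if $\omega=m\kappa z$ and $\im z>0$, the linearized Vlasov equation with potential $e^{-i\omega t}\psi$ is solved by $e^{-i\omega t}g$, where
\[
g=w_\kappa\psi-(zw_\kappa-a_\kappa)(z-X)^{-1}\iota\psi\in L^6 .
\]
The Poisson equation becomes $B(z)\psi=0$, with
\begin{equation}\label{B}
B(z)=-\frac{\Delta}{4\pi}-\iota^*w_\kappa\iota+\iota^*(zw_\kappa-a_\kappa)(z-X)^{-1}\iota .
\end{equation}
We will find a kernel at a point $z$ near $\tau\Omega$ with $\im z$ of order $\kappa$. We need three facts about $X$.

\begin{lemma}\label{soft}
Let $\zeta$ be a bounded Borel function on $\real$ that is continuous at $0$ and tends to zero at infinity. Then $\zeta(X)\iota\to\zeta(0)P\iota_0$ in norm as $\kappa\to0$.
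\end{lemma}
\begin{proof}
Let $g$ be smooth with compact support in $\{E_0<0,\Lambda>0\}$. If $g=Pg$, then $Xg=O(\kappa)$, so the spectral measure of $g$ concentrates at $0$. In general $\cL_0g=m\kappa Xg+O(\kappa^2)$, so the spectral measure of $\cL_0g$ escapes to infinity. By Lemma \ref{angle}, $\lambda_k\ne0$ almost everywhere for $k\ne0$. Thus the functions $\cL_0g$ are dense in the range of $1-P$. This gives strong convergence on $L^2(\{E_0<0\})$, and $\iota_0$ is compact.
\end{proof}

Choose $c_0>0$ so that $\lambda_k$, $k\in\cR$, is bounded away from zero on $\{\Lambda\le2c_0\}$. Then decrease $e$ so that the orbits in $\mathcal D$ with $\Lambda\ge c_0/2$ stay in a compact subset of $B_R$. Let $\chi(E_0,\Lambda)$ be a smooth cutoff supported in $\{E_0<e,\Lambda>c_0\}$ and equal to $1$ on $\{E_0\le e/2,\Lambda\ge2c_0\}$. The resonant part of $u$ is
\[
u^\res=\chi\sum_{k\in\cR}u_k .
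\]

\begin{lemma}\label{resonant}
Fix $c>0$, and let $c\le|z|\le1/c$ and $\im z\ge c\kappa$. For $b=w$ and $b=a$ there is a real constant $c_b$ such that, uniformly in $z$,
\begin{equation}\label{plemelj}
\big\langle b(E_\kappa)(z-X)^{-1}u^\res,u^\res\big\rangle=m\kappa\big(c_b-i\pi W_b[u]+o(1)\big).
\end{equation}
Moreover $\|(i-X)^{-1}u^\res\|=O(\kappa^{1/2})$.
\end{lemma}
\begin{proof}
\emph{Step 1: removal of the flattening.} The function $\Psi^{(2)}$ has only weights with $n=0,\pm2$. Since $\frac\pi2<\Theta<\pi$, the corresponding $\lambda_k$ with $k\ne0$ are bounded away from zero near the support of $\chi$. So $\Psi^{(2)}-P\Psi^{(2)}$ is there the Poisson bracket of $E_0$ with a smooth real axisymmetric function. We cut this function off and let $\Xi$ be its Hamiltonian flow at time $\pm\kappa^2$. With the proper sign, near the support of $\chi$,
\[
E_\kappa\circ\Xi=E_0-\kappa^2P\Psi^{(2)}+\kappa^4Z,
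\]
where $Z$ is axisymmetric and bounded in every $C^k$. By \eqref{funk}, $P\Psi^{(2)}$ is a smooth function of $(E_0,\Lambda,L_3)$. Consider functions of weight $k$ and wave number $m$ that vanish outside the support of $\chi$. On them the conjugated operator $\cL'$ is
\[
\cL'=\tilde\lambda_k+\kappa^4\mathcal Z,\qquad\mathcal Z=-i\{\cdot,Z\}.
\]
Here $\tilde\lambda_k=\lambda_k+O(\kappa^2)$ is a smooth real function of $(E_0,\Lambda,L_3)$.

\emph{Step 2: an approximate resolvent.} Let $\omega=m\kappa z$ and $d_k=\omega-\tilde\lambda_k$, so that $|d_k|\gtrsim\kappa^2$. Fix $k\in\cR$. Since $d\lambda_k\ne0$ where $\lambda_k=0$, on the support of $\chi$ we have
\begin{equation}\label{dk}
\|d_k^{-p}\|_{L^2}\lesssim\kappa^{1-2p},\qquad p=1,2,3 .
\end{equation}
For each fixed $k'\ne0$ we also have
\begin{equation}\label{gap}
|d_k|+|d_{k+k'}|\gtrsim\kappa .
\end{equation}
Indeed, if $k'$ is not parallel to $k$, then $\lambda_k$ and $\lambda_{k'}$ have no common zero. If $k'=sk$, then $(1+s)d_k-d_{k+k'}=s\omega+O(\kappa^2)$.

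The torus average of $\mathcal Z\tilde\lambda_k$ vanishes, because $PZ$ Poisson commutes with $E_0$, $\Lambda$ and $L_3$. Let $q_{k'}=\chi u_k(\mathcal Z\tilde\lambda_k)_{k'}$, a Lipschitz function of weight $k+k'$, and define
\[
g^k=\frac{\chi u_k}{d_k}+\kappa^4\sum_{0<|k'|\le K}\frac{q_{k'}}{d_k^2\,d_{k+k'}} .
\]
A direct computation gives
\[
\chi u_k-(\omega-\cL')g^k=\kappa^4\frac{\mathcal Z(\chi u_k)}{d_k}+\frac{\kappa^4}{d_k^2}\sum_{|k'|>K}q_{k'}+\kappa^8\sum_{0<|k'|\le K}\mathcal Z\Big(\frac{q_{k'}}{d_k^2d_{k+k'}}\Big).
\]
By \eqref{dk}, the first term is $O(\kappa^3)$ in $L^2$. The second is at most $\epsilon_K\kappa$, where $\epsilon_K\to0$ as $K\to\infty$ by the smoothness of $Z$. Each summand of the third is bounded by a multiple of
\[
\kappa^8\big(|d_k|^{-3}|d_{k+k'}|^{-1}+|d_k|^{-2}|d_{k+k'}|^{-2}\big).
\]
Where $|d_{k+k'}|\gtrsim\kappa$, this is $O(\kappa^2)$ in $L^2$ by \eqref{dk}. Elsewhere $|d_k|\gtrsim\kappa$ by \eqref{gap}, and it is $O(\kappa^2)$ pointwise. The same splitting shows that $g^k-\chi u_k/d_k$ is $O(\kappa)$ in $L^1$ and $O(1)$ in $L^2$.

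Let $K\to\infty$ slowly as $\kappa\to0$, and put $g=\sum_{\cR}g^k$. We obtain
\[
\|(\omega-\cL')g-u^\res\|=o(\kappa),\qquad\|g\|\lesssim\kappa^{-1},\qquad\Big\|g-\sum_\cR\frac{\chi u_k}{d_k}\Big\|_{L^1}=o(1).
\]

\emph{Step 3: conclusion.} It follows that $\|(\omega-\cL')^{-1}u^\res\|\lesssim\kappa^{-1}$, and the same holds for $\bar\omega$. The weight $b(E_\kappa\circ\Xi)$ commutes with $\cL'$. So errors of size $o(\kappa)$ in $u^\res$ change the matrix element of $(\omega-\cL')^{-1}$ by $o(1)$. This covers the error in Step 2, and also $u^\res\circ\Xi-u^\res=O(\kappa^2)$. Since $b$ is H\"older continuous and $\|g\|_{L^1}\lesssim|\log\kappa|$, we may then replace the weight by $b(E_0)$. By orthogonality, the left side of \eqref{plemelj} equals
\[
m\kappa\Big(\sum_\cR\iint\frac{b(E_0)\chi^2|u_k|^2}{\omega-\tilde\lambda_k}\,dx\,dv+o(1)\Big).
\]
The Plemelj formula gives \eqref{plemelj}. The same argument with $b=1$ and $z=i$ gives $\langle(i-X)^{-1}u^\res,u^\res\rangle=O(\kappa)$. The imaginary part of this is the last assertion.
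\end{proof}

\begin{lemma}\label{split}
In $L^2$ we have $\iota u=u^0+Xu^1+\one_\kappa u^\res+O(\kappa^{3/5})$, where
\[
\|u^0-\one_\kappa Pu\|+\|Xu^0\|+\|u^1\|=O(\kappa^{3/5}).
\]
\end{lemma}
\begin{proof}
Let $\delta=\kappa^{3/5}$. Let $\eta$ be a smooth function of $\Lambda/\delta$ that vanishes for $\Lambda\le\delta$ and equals $1$ for $\Lambda\ge2\delta$. The set $\{\Lambda\le2\delta\}$ has volume $O(\delta^2)$, so $(1-\eta)u$ and $(1-\eta)Pu$ are $O(\delta)$ in $L^2$. Since $u$ is Lipschitz, Parseval's identity on the torus gives the pointwise bounds
\[
\sum|u_k|^2\lesssim1,\qquad\sum|\nabla u_k|^2\lesssim\Lambda^{-2}.
\]
Set $u^0=\one_\kappa\eta Pu$. Then $\|Xu^0\|\lesssim\kappa\|\nabla(\eta Pu)\|\lesssim\kappa|\log\kappa|^{1/2}$.

On $\{E_0\le e/2\}$, every nonzero component of $u-Pu-u^\res$ has $|\lambda_k|\gtrsim\Lambda(1+|j|)$, by Lemma \ref{angle}. Also $|\nabla\lambda_k|\lesssim1+|j|$, and only finitely many $n$ occur. Dividing each component by $\lambda_k$, we find $g$ supported in $\{\Lambda\ge\delta\}$ with
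\[
\eta(u-Pu-u^\res)=\cL_0g,\qquad|g|\lesssim\Lambda^{-1},\qquad|\nabla g|\lesssim\Lambda^{-2}.
\]
Hence $\cL_0g=\cL_\kappa g+O(\kappa^2/\delta)$ in $L^2$. We take $u^1=m\kappa\one_\kappa g$.
\end{proof}

\section{Growing Modes}\label{growing}

Fix $\tau_0\in(0,1)$. Let $I$ be a compact interval that does not contain $0$ and whose interior contains $\tau\Omega$ for all $\tau\in[\tau_0,1]$. Let $\Pi$ be the spectral projection of $X$ on $I$. By Lemmas \ref{soft}--\ref{split},
\begin{equation}\label{window}
\|\Pi\iota\|=o(1),\qquad\|\Pi u^\res\|=O(\kappa^{1/2}),\qquad\|\Pi(\iota u-\one_\kappa u^\res)\|=o(\kappa^{1/2}).
\end{equation}
We write $B=B^\out+S$, where
\[
S(z)=\iota^*(zw_\kappa-a_\kappa)\Pi(z-X)^{-1}\iota .
\]
We also define the scalar function
\[
S^\res(z)=\big\langle(zw-\tau a)(E_\kappa)\,\Pi(z-X)^{-1}u^\res,u^\res\big\rangle .
\]

\begin{proposition}\label{reduce}
There are real functions $x_\kappa(\tau)$ that converge to $\tau\Omega$ in $C^1[\tau_0,1]$, and a compact subset $\mathcal V$ of the open upper half plane, with the following property. Suppose that for some choice of $\tau=\tau(\kappa)$, uniformly for $z\in x_\kappa(\tau)+\kappa\mathcal V$,
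\begin{equation}\label{good}
\|S\|=o(1),\qquad\|Su\|+\|S^*u\|=o(\kappa^{1/2}),\qquad\langle Su,u\rangle-S^\res=o(\kappa).
\end{equation}
Then for small $\kappa$ the galaxy $Q_{\kappa,\tau}$ has a growing mode that satisfies \eqref{omega}.
\end{proposition}
\begin{proof}
The operator $B^\out$ is analytic in $(z,\tau)$ for $z$ in a fixed neighborhood of $\tau\Omega$. For real $\tau$ it satisfies $B^\out(z)^*=B^\out(\bar z)$. By Lemma \ref{soft} it converges there in norm to
\[
B_0(z)=M-\frac\tau zN_a .
\]
The function $\one_{\real\setminus I}(\xi)/(z-\xi)$ is both $1/z+O(|\xi|)$ and $O(1/(1+|\xi|))$. So Lemmas \ref{resonant} and \ref{split} give
\[
(1-\Pi)(z-X)^{-1}\iota u=z^{-1}\one_\kappa Pu+O(\kappa^{1/2}).
\]
Since $w$ and $a$ have bounded variation, $w_\kappa-w(E_0)$ and $a_\kappa-\tau a(E_0)$ are $O(\kappa)$ in $L^2$. Therefore
\begin{equation}\label{offdiag}
B^\out(z)u=(1-\tau\Omega/z)Mu+O(\kappa^{1/2}).
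\end{equation}

Split $H$ into the span of $u$ and its $M$-orthogonal complement. Because the mode is simple, the block of $B_0(z)$ on the complement is invertible for $z$ near $\tau\Omega$. Thus the scalar Schur complement $d^\out(z)$ of $B^\out$ is defined. It is analytic, real for real $z$, and converges to $1-\tau\Omega/z$. So it has a simple real zero $x_\kappa(\tau)$, which converges to $\tau\Omega$ together with its derivative in $\tau$.

By \eqref{offdiag}, the off-diagonal blocks of $B^\out$ are $O(\kappa^{1/2})$. Under \eqref{good}, the Schur complement $d$ of $B$ therefore satisfies
\[
d=d^\out+S^\res+o(\kappa).
\]
To evaluate $S^\res$ we use \eqref{plemelj} and subtract the part outside $I$. For $b=w,a$ that part is
\[
\big\langle b(E_\kappa)(1-\Pi)(z-X)^{-1}u^\res,u^\res\big\rangle=\big\langle b(E_\kappa)(i-X)^{-1}u^\res,u^\res\big\rangle+O\big(\|(i-X)^{-1}u^\res\|^2\big).
\]
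It is $O(\kappa)$ by Lemma \ref{resonant}. It is also analytic in a fixed neighborhood and real on the real axis. So it changes by only $O(\kappa^2)$ when $z$ moves by $O(\kappa)$. Altogether,
\[
\kappa^{-1}d(x_\kappa+\kappa\zeta)=\frac{\zeta}{\tau\Omega}+r_\kappa-i\pi m\tau W_{\Omega w-a}[u]+o(1),
\]
where $r_\kappa$ is real, uniformly bounded, and independent of $\zeta$. The main term vanishes at $\zeta=-\tau\Omega r_\kappa+im\tau^2\Gamma$. Since $\Gamma>0$, we can choose $\mathcal V$ to contain a fixed neighborhood of all such points. By Rouch\'e's theorem, $d$ has a zero with $\zeta$ within $o(1)$ of this point. There $B$ has a kernel.
\end{proof}

It remains to establish \eqref{good}. We first treat the affine case, where the flow is explicit.

\begin{proof}[Proof of Theorem \ref{criterion} for affine $\phi$]
For small $\kappa$ we have $\Psi_\kappa=\Psi_0$, $a_\kappa=\tau a(E_0)$ and $w_\kappa=w(E_0)-\tau\kappa L_3a'(E_0)$. The part of $B$ that does not contain $L_3$ commutes with rotations. The other part is one component of a vector under rotations, so it changes the degree by at most one. It also commutes with $(x,v)\mapsto(-x,-v)$, so it preserves the parity of the degree. Hence $B$ does not couple different degrees, and we may apply Proposition \ref{reduce} with $H_l$ in place of $H$. For $\psi,\psi'\in H_l$,
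\[
\langle S\psi,\psi'\rangle=m\kappa\sum_k\iint_{\lambda_k\in m\kappa I}\frac{(zw_\kappa-a_\kappa)\,\psi_k\overline{\psi'_k}}{\omega-\lambda_k}\,dx\,dv .
\]
Only $k\in\cR$ and $k=(-n/2,n)$ with $n\ne0$ contribute. Since $|\psi|\lesssim r^{-1/2}\|\psi\|$ and $r\gtrsim\Lambda$, we have $|\psi_k|\lesssim\Lambda^{-1/2}\|\psi\|$. For $k\in\cR$ the integral is therefore $O(|\log\kappa|)\|\psi\|\|\psi'\|$.

For $k=(-n/2,n)$, the integral runs over a region where $\Lambda$ is comparable to $\kappa$ and $|\partial_\Lambda\lambda_k|$ is comparable to $1$. The factor $\Lambda$ in the volume element gives the same bound. For the bounded function $u$ it gives the better bound $O(\kappa|\log\kappa|)$. Thus
\[
\|S\|=O(\kappa|\log\kappa|),\qquad\langle Su,u\rangle-S^\res=O(\kappa^2|\log\kappa|),
\]
and \eqref{good} holds for every $\tau\in[\tau_0,1]$.
\end{proof}

For general $\phi$ we know nothing about the fine structure of the spectrum of $X$. We use instead the following classical fact \cite[Ch.~II]{Stein}. Let $\sigma$ be a measure on $\real$ with values in a Hilbert space and with total variation $\|\sigma\|$. Let $\sigma^\#(x)$ be the supremum of $\|\int(z-\xi)^{-1}d\sigma(\xi)\|$ over a two-sided cone of fixed aperture with vertex $x$. Then
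\begin{equation}\label{weak}
|\{x\ |\ \sigma^\#(x)>s\}|\le C\|\sigma\|/s .
\end{equation}

\begin{proof}[Proof of Theorem \ref{criterion} for general $\phi$]
We first show that the Hilbert-Schmidt norm satisfies
\begin{equation}\label{HS}
\|\Pi\iota\|_{HS}\to0 .
\end{equation}
Let $g=\one_\kappa\Pi g_0$ with $\|g_0\|\le1$. Then $\cL_\kappa g$ is bounded in $L^2$, and
\[
v\cdot\nabla_xg=i\cL_\kappa g-\nabla_v\cdot(g\nabla\Psi_\kappa).
\]
The averaging lemma of DiPerna and Lions \cite{DL} states that for such an equation $\int g\,dv$ is bounded in $H^{1/4}$. So $\iota^*\Pi$ factors, with a uniform bound, through the inclusion of $H^{1/4}$ of a fixed ball into $H^*$. For fixed $m$, the $j$th Neumann eigenvalue of the Laplacian on a ball grows at least linearly in $j$. Hence the singular values of $\Pi\iota$ are $O(j^{-5/8})$, uniformly in $\kappa$. This sequence is square summable, and $\|\Pi\iota\|\to0$. So \eqref{HS} follows by dominated convergence.

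Let $b_\kappa$ be one of the four weights given by $w_\kappa$ and $a_\kappa$ at $\tau=0$ and $\tau=1$. Let $b(E_\kappa)$ be its leading term. For a Borel set $J\subset I$ put
\[
\sigma_1(J)=\iota^*b_\kappa\one_J(X)\iota,\qquad\sigma_2(J)=\sigma_1(J)u,
\]
\[
\sigma_3(J)=\langle\sigma_1(J)u,u\rangle-\langle b(E_\kappa)\one_J(X)u^\res,u^\res\rangle .
\]
We regard $\sigma_1$ as taking values in the Hilbert-Schmidt operators. By the Cauchy-Schwarz inequality, \eqref{window} and \eqref{HS}, there is $\epsilon_\kappa\to0$ such that
\[
\|\sigma_1\|\le\epsilon_\kappa^2,\qquad\|\sigma_2\|\le\epsilon_\kappa^2\kappa^{1/2},\qquad\|\sigma_3\|\le\epsilon_\kappa^2\kappa .
\]
Take the cone in \eqref{weak} wide enough to contain $\mathcal V$. Outside a set of $x$ of measure $O(\epsilon_\kappa)$ we have
\[
\sigma_1^\#\le\epsilon_\kappa,\qquad\sigma_2^\#\le\epsilon_\kappa\kappa^{1/2},\qquad\sigma_3^\#\le\epsilon_\kappa\kappa .
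\]
This set does not depend on $\tau$. The quantities in \eqref{good} are combinations, with bounded coefficients, of the Cauchy transforms of these measures at $z$ and $\bar z$. So \eqref{good} holds whenever $x_\kappa(\tau)$ lies outside the set. Since $x_\kappa'\to\Omega\ne0$, this excludes a set of $\tau\in[\tau_0,1]$ of measure $O(\epsilon_\kappa)$. Finally we let $\tau_0\to0$ slowly with $\kappa$. This proves Theorem \ref{criterion}, and with it Theorem \ref{main}.
\end{proof}

\section{Nonlinear Instability}\label{nonlin}

The growth rate may be much smaller than the rate at which nearby orbits separate. For this reason we never differentiate the perturbation. We compare the flows using a small H\"older exponent instead.

\begin{proof}[Proof of Theorem \ref{nonlinear}]
Fix $0<e<-\alpha$, so that $\{E<e\}$ is bounded, and let $\|\cdot\|$ be the norm of $L^6(\{E<e\})$. The linearized operator is $\mathbf L=-D+\mathbf K$, where
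\[
D=v\cdot\nabla_x+\nabla U\cdot\nabla_v,\qquad\mathbf Kg=-\nabla\psi_g\cdot\nabla_vQ,\qquad\psi_g=\frac1{|\cdot|}*\int g\,dv .
\]
The operators $e^{-tD}$ are isometries. Since $\nu>1$, $\nabla_vQ$ is H\"older continuous. So $\mathbf K$ maps $L^6$ into a H\"older space, and in particular it is compact. Hence $e^{t\mathbf L}-e^{-tD}$ is compact. It follows that there is an eigenvalue $\lambda$ of maximal real part $\gamma>0$, and that $\|e^{t\mathbf L}\|\le C_{\gamma'}e^{\gamma't}$ for every $\gamma'>\gamma$.

Let $\ell$ be a Lipschitz constant of the vector field $D$. Choose $0<\theta\le1/(6\nu)$ below the H\"older exponent above and with $\theta\ell\le\gamma/2$. Let $g_*$ be an eigenfunction for $\lambda$, real if $\lambda$ is real. The formula
\[
g_*=\int_0^\infty e^{-\lambda s}e^{-sD}\mathbf Kg_*\,ds
\]
shows that $g_*\in C^\theta$ and that $g_*=0$ where $Q=0$. The set $\{0<Q<C\delta\}$ has measure $O(\delta^{1/\nu})$. So a sufficiently fine mollification of $(Q+\delta\re g_*)_+$ gives $f(0)\in C_c^\infty(\{E<e/2\})$ with $f(0)\ge0$ and
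\[
\|f(0)-Q\|_{L^\infty}\le C\delta,\qquad\|f(0)-Q-\delta\re g_*\|\le C\delta^{1+\theta}.
\]
The solution $f=Q+g$ is global and smooth \cite{Pf}.

Put $\epsilon(t)=\delta e^{\gamma t}$. Consider times up to which $\|g\|\le2\|g_*\|\epsilon$ and $\epsilon\le\epsilon_1$, where $\epsilon_1$ is a small constant. Then $\|\nabla\psi_g\|_{L^\infty}\le C\epsilon$. The energy $E$ changes by $O(\epsilon_1)$ along characteristics, so the support stays in $\{E<e\}$. Let $\Phi_{s,t}$ and $\Phi^0_{s,t}$ be the characteristic flows of $f$ and of $Q$ from time $t$ back to time $s$. We have
\[
g(t)=g(0)\circ\Phi_{0,t}+\int_0^t(\mathbf Kg(s))\circ\Phi_{s,t}\,ds,\qquad|\Phi_{s,t}-\Phi^0_{s,t}|\le Ce^{\ell(t-s)}\epsilon(t).
\]
We replace $g(0)$ by $\delta\re g_*$ and then $\Phi$ by $\Phi^0$. This gives
\[
g(t)=\delta e^{-tD}\re g_*+\int_0^te^{-(t-s)D}\mathbf Kg(s)\,ds+\mathbf r(t),
\]
where by H\"older continuity
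\[
\|\mathbf r(t)\|\le C\delta^{1+\theta}+C\epsilon(t)^\theta\Big(\delta e^{\theta\ell t}+\int_0^t\epsilon(s)e^{\theta\ell(t-s)}ds\Big)\le C\epsilon(t)^{1+\theta}.
\]
By Duhamel's formula with $\gamma'=(1+\theta/2)\gamma$,
\[
g(t)-\delta\re(e^{\lambda t}g_*)=\mathbf r(t)+\int_0^te^{(t-s)\mathbf L}\mathbf K\mathbf r(s)\,ds=O(\epsilon(t)^{1+\theta}).
\]
For small $\epsilon_1$ this improves the assumed bound on $\|g\|$. So it holds until the time $t_\delta$ at which $\epsilon=\epsilon_1$.

At that time $g$ lies within $O(\epsilon_1^{1+\theta})$ of a vector of size comparable to $\epsilon_1$ in the span of $\re g_*$ and $\im g_*$. The operator $\mathbf L$ is invertible on this span. On the other hand, near $Q$ the states $Q\circ\sigma$ form a finite dimensional $C^1$ manifold in $L^1$. They are all steady, so its tangent space lies in the kernel of $\mathbf L$. The two finite dimensional spaces therefore meet only at $0$. For $\epsilon_1$ small, the $L^1$ distance from $f(t_\delta)$ to the manifold is thus at least $c\epsilon_1=:\epsilon_0$.
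\end{proof}

\begin{thebibliography}{99}
\bibitem{APP} A.~J. Allen, P.~L. Palmer and J. Papaloizou, \emph{Mon. Not. R. Astron. Soc.} 256 (1992), 695.
\bibitem{Breen} P.~G. Breen, S. Rozier, D.~C. Heggie and A.~L. Varri, The kinematic richness of star clusters II. Stability of spherical anisotropic models with rotation, arXiv:2102.04383.
\bibitem{DL} R.~J. DiPerna and P.-L. Lions, Global weak solutions of Vlasov-Maxwell systems, \emph{Comm. Pure Appl. Math.} 42 (1989), 729--757.
\bibitem{FS} J.~L. Friedman and B.~F. Schutz, Secular instability of rotating Newtonian stars, \emph{Astrophys. J.} 222 (1978), 281--296.
\bibitem{GL} Y. Guo and Z. Lin, Unstable and stable galaxy models, \emph{Comm. Math. Phys.} 279 (2008), 789--813.
\bibitem{GS} Y. Guo and W.~A. Strauss, Instability of periodic BGK equilibria, \emph{Comm. Pure Appl. Math.} 48 (1995), 861--894.
\bibitem{Henon} M. H\'enon, L'amas isochrone, \emph{Ann. Astrophys.} 22 (1959), 126.
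\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1976.
\bibitem{LMR} M. Lemou, F. M\'ehats and P. Rapha\"el, Orbital stability of spherical galactic models, \emph{Invent. Math.} 187 (2012), 145--194.
\bibitem{Lin} Z. Lin, Nonlinear instability of periodic BGK waves for Vlasov-Poisson system, \emph{Comm. Pure Appl. Math.} 58 (2005), 505--528.
\bibitem{LB} D. Lynden-Bell, Can spherical clusters rotate?, \emph{Mon. Not. R. Astron. Soc.} 120 (1960), 204.
\bibitem{LBK} D. Lynden-Bell and A.~J. Kalnajs, On the generating mechanism of spiral structure, \emph{Mon. Not. R. Astron. Soc.} 157 (1972), 1.
\bibitem{Merritt} D. Merritt, Elliptical galaxy dynamics, \emph{Publ. Astron. Soc. Pac.} 111 (1999), 129.
\bibitem{Meza} A. Meza, Stability of rotating spherical stellar systems, arXiv:astro-ph/0208565.
\bibitem{NT} R.~W. Nelson and S. Tremaine, The damping and excitation of galactic warps by dynamical friction, \emph{Mon. Not. R. Astron. Soc.} 275 (1995), 897.
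\bibitem{PPA} J. Papaloizou, P.~L. Palmer and A.~J. Allen, \emph{Mon. Not. R. Astron. Soc.} 253 (1991), 129.
\bibitem{Pf} K. Pfaffelmoser, Global classical solutions of the Vlasov-Poisson system in three dimensions for general initial data, \emph{J. Differential Equations} 95 (1992), 281--303.
\bibitem{Rein} G. Rein, Stationary and static stellar dynamic models with axial symmetry, \emph{Nonlinear Anal.} 41 (2000), 313--344.
\bibitem{RG} G. Rein and Y. Guo, Stable models of elliptical galaxies, \emph{Mon. Not. R. Astron. Soc.} 344 (2003), 1296--1306.
\bibitem{Rozier} S. Rozier, J.-B. Fouvry, P.~G. Breen, A.~L. Varri, C. Pichon and D.~C. Heggie, Mapping the stability of stellar rotating spheres via linear response theory, arXiv:1902.09299.
\bibitem{SV} J.~A. Sellwood and M. Valluri, Instabilities of a family of oblate stellar spheroids, \emph{Mon. Not. R. Astron. Soc.} 287 (1997), 124.
\bibitem{Stein} E.~M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
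\bibitem{SW17} W.~A. Strauss and Y. Wu, Steady states of rotating stars and galaxies, \emph{SIAM J. Math. Anal.} 49 (2017), 4865--4914.
\bibitem{SW22} W.~A. Strauss and Y. Wu, Global continuation of a Vlasov model of rotating galaxies, arXiv preprint, March 2022.
\end{thebibliography}
\end{document}
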